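\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Ci}{\mathcal{C}^{\infty}}
\newcommand{\Cu}{\mathcal{C}^{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\y}{\mathbf{y}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Resonances and structural stability]{Spectral analysis of smooth flows:\\ Resonances and structural stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the theory of Pollicott-Ruelle resonances. Suppose that the generator of a smooth flow has discrete spectrum in an explicit half-plane, either on an anisotropic Sobolev space or on an arbitrary Banach space of distributions on which the nearby flows also act. Then the flow satisfies Axiom A and strong transversality, and this characterizes such flows. For flows without fixed points, we also show that structural stability is equivalent to the meromorphic continuation of the Laplace transformed correlations of all nearby flows.
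\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $n\geq2$, and let $V$ be a smooth ($\Ci$) vector field on $M$ with flow $\varphi^t$. An observable $\psi_0$ is carried by the flow to $\cL^t\psi_0:=\psi_0\circ\varphi^{-t}$, the solution of
$$\boxed{\partial_t\psi=-V\psi,\qquad\psi|_{t=0}=\psi_0.}$$
A spectral description of this equation for large times requires a Banach space on which $-V$ has discrete spectrum far to the left of the imaginary axis. The purpose of this article is to determine for which vector fields such spaces exist.

The class of known examples has grown in several steps. After the work of Blank, Keller and Liverani on diffeomorphisms~\cite{BKL}, Anosov flows were treated by Butterley and Liverani~\cite{BL}, and then microlocally by Faure and Sj\"ostrand~\cite{FS} and by Dyatlov and Zworski~\cite{DZ}. Dyatlov and Guillarmou dealt with a neighborhood of a basic set~\cite{DG}. Dang and Rivi\`ere built a global theory for linearizable Morse-Smale flows~\cite{DR1}, and they computed the resonances and the resonant states in~\cite{DR2}, which is the starting point of the present work. Meddane then covered all Axiom A flows with strong transversality~\cite{Me}, whose resonances were further studied by Jin and Tao~\cite{JT}. All these works go from hyperbolicity to the spectrum. We go in the other direction, and we find that Meddane's class cannot be enlarged.

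\subsection{Correlations and discrete spectrum}\label{ss:def}
Given $\psi_1,\psi_2\in\Ci(M)$ and $\re z>0$, we set
$$\boxed{\widehat C_{\psi_1,\psi_2}(z)=\int_0^\infty e^{-tz}\int_M\psi_1\,\cL^t\psi_2\,dx\,dt.}$$
We say that $V$ has \emph{meromorphic correlations} if all these functions extend meromorphically to $\C$. Their poles are the \emph{Pollicott-Ruelle resonances}.

A Banach space $\cB$ is \textbf{admissible} for $V$ if there are continuous inclusions $\Ci(M)\subset\cB\subset\mathcal D'(M)$, the first one being dense, and if $(\cL^t)_{t\geq0}$ is a strongly continuous semigroup on $\cB$. We say that $V$ has \textbf{discrete spectrum on $\cB$ in $\{\re z>-A\}$} if the resolvent
$$R(z)=\int_0^\infty e^{-tz}\cL^t\,dt:\cB\to\cB$$
extends meromorphically to this half-plane, with polar parts of finite rank.

The usual spaces are the \emph{anisotropic Sobolev spaces} $\mathcal H^m=\mathbf A_m^{-1}L^2(M)$. Here $m\in\Ci(S^*M,\R)$, and $\mathbf A_m$ is an invertible elliptic operator with symbol $\la\xi\ra^{m(x,\xi/|\xi|)}$ for large $\xi$, see~\cite[Appendix]{FRS}. We assume no relation between $m$ and the dynamics. We shall also consider abstract spaces, and we call $\cB$ \textbf{robust} for $V$ if it is admissible for every vector field in some $\Ci$ neighborhood of $V$. A common space for nearby flows is what makes perturbation theory possible, as in the study of linear response or of the Fried conjecture~\cite{BL,GB,DGRS}.

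\subsection{Relation to the stability conjecture}
By the theorems of Robinson~\cite{Ro}, Hayashi~\cite{Ha} and Wen~\cite{We}, a flow is $\Cu$ structurally stable if and only if it satisfies Axiom A and strong transversality. Our results are therefore spectral characterizations of structural stability. Their closest ancestors are the theorems of Mather~\cite{Mat} and Ma\~n\'e~\cite{Ma}, where hyperbolicity is read off the action of a diffeomorphism on continuous vector fields, and the theorem of Franks on time dependent stability~\cite{Fr}. On vector fields, the derivative of the dynamics appears directly in the operator. Here the flow acts on scalar functions and the norm is unknown.

On the spectral side, lower bounds on the essential spectrum that hold for large classes of Banach spaces are known in the presence of discontinuities~\cite{BCJ,BS}. We are not aware of an earlier result deriving uniform hyperbolicity from the existence of resonances.

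\section{Statement of the main results}

All vector fields are smooth unless otherwise stated. We set
$$L:=1+\|\nabla V\|_{\infty},\qquad A_0:=250\,n\,L.$$

\subsection{Flows with discrete spectrum}
Our first Theorem applies to every smooth flow, with or without fixed points.

\medskip\noindent\fbox{\begin{minipage}{0.96\textwidth}
\begin{theo}\label{t:main}
The following properties are equivalent.
\begin{enumerate}
\item $V$ satisfies Axiom A and strong transversality.
\item $V$ has discrete spectrum in $\{\re z>-A_0\}$ on some robust Banach space.
\item $V$ has discrete spectrum in $\{\re z>-A_0\}$ on some admissible anisotropic Sobolev space.
\item $V$ has a $\Cu$ neighborhood $\mathcal U$ with the following property. For every $A>0$, there is an anisotropic Sobolev space which is admissible for all $V'\in\mathcal U$, and on which they all have discrete spectrum in $\{\re z>-A\}$.
\end{enumerate}
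\end{theo}
\end{minipage}}\medskip

The main content is that each of (2) and (3) implies (1). The implication $(1)\Rightarrow(4)$ is a uniform version of Meddane's theorem, known for Anosov flows from~\cite{GB,DGRS}, and we give a short proof of it.

Let us comment on the hypotheses. Property (3) involves no perturbation of $V$. In (2), nothing is assumed on the form of the norm or on the spectrum of the nearby flows. These flows only need to be close to $V$ in the $\Ci$ topology, and the proof uses no closing or connecting lemma. The Theorem also contains an all-or-nothing principle: if the spectrum is discrete up to the line $\re z=-A_0$, then the correlations are meromorphic on all of $\C$. We did not try to optimize $A_0$, and the Theorem does not exclude a small spectral gap for other flows.

\begin{coro}\label{c:classes}
For a gradient flow, or for a flow whose nonwandering set consists of finitely many orbits, properties (2), (3) and (4) hold if and only if the flow is Morse-Smale. For a flow preserving a smooth volume, they hold if and only if the flow is Anosov.
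\end{coro}

Indeed, (1) is the Morse-Smale property in the first two cases, while in the last one every point is nonwandering. Thus Smale's transversality, which is assumed in~\cite{DR1,DR2}, is necessary. The Theorem also rules out flows with a Lorenz attractor, with a homoclinic tangency or with a single nonhyperbolic closed orbit.

\subsection{A characterization by correlation functions}
Our second Theorem mentions neither a function space nor the rank of the poles.

\medskip\noindent\fbox{\begin{minipage}{0.96\textwidth}
\begin{theo}\label{t:corr}
Suppose that $V$ does not vanish. Then $V$ satisfies Axiom A and strong transversality if and only if every smooth vector field in some $\Cu$ neighborhood of $V$ has meromorphic correlations.
\end{theo}
\end{minipage}}\medskip

One cannot ask this of $V$ alone, since the generator of a free circle action has meromorphic correlations. The same example with $\cB=L^2(M)$ shows that the finite rank condition is needed in Theorem~\ref{t:main}. Unlike Theorem~\ref{t:main}, Theorem~\ref{t:corr} relies on a deep result of $\Cu$ dynamics, due to Gan and Wen~\cite{GW}. We do not prove a version of it in the $\Ci$ topology or for flows with fixed points.

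\subsection{Ideas of the proofs}
Property (1) fails exactly when some nonzero covector annihilating $V$ has a bounded orbit. As with trapped rays in scattering theory~\cite{Ra}, one would like to follow a wave packet along this orbit. However, a packet of frequency $\lambda$ stays localized only for a time comparable to $\log\lambda$, while the norm of $\cB$ may differ from that of $L^2$ by an arbitrarily large power of $\lambda$. A single packet therefore gives no information.

Our main step is to show that a packet can be \emph{renewed} by averaging over nearby flows, at a cost $\lambda^n$ whose exponent does not depend on $\cB$. Between two renewals, the spectral hypothesis gains a larger power of $\lambda$. The norm of the packets then decays exponentially along the whole trapped orbit, which is absurd.

For Theorem~\ref{t:corr}, the problem is to separate a bad orbit from all the others. We start from small time changes and use analytic continuation in their parameters to insert \emph{absorbing screens} in the flow. The correlations of the remaining orbits are given by explicit power series which are not meromorphic.

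\subsection{Organization of the article}
Section~\ref{s:dyn} translates property (1) into the absence of trapped covectors, and section~\ref{s:spaces} constructs the spaces in (4). The renewal of wave packets is proved in section~\ref{s:renewal}, and the proof of Theorem~\ref{t:main} is completed in section~\ref{s:proof}. Section~\ref{s:screens} proves Theorem~\ref{t:corr}, using normal forms that are collected in the appendix.

\section{Axiom A flows and trapped covectors}\label{s:dyn}

\subsection{A brief reminder}
The flow satisfies \textbf{Axiom A}~\cite{Sm} if its nonwandering set is the disjoint union of finitely many hyperbolic fixed points and of a compact hyperbolic set in which closed orbits are dense. Every $x\in M$ then lies on the stable manifold $W^s(x)$ of a nonwandering orbit and on the unstable manifold $W^u(x)$ of another one. These are the weak manifolds, which are invariant under the flow. \textbf{Strong transversality} means that $T_xW^s(x)+T_xW^u(x)=T_xM$ for every $x$.

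A diffeomorphism $g$ lifts to $T^*M$ as $\hat g(x,\xi)=(g(x),(d_xg)^{-T}\xi)$. We write $\Phi^t$ for the lift of $\varphi^t$ and $\widehat V$ for its generator. For $\rho=(x,\xi)$ we set $|\rho|=|\xi|$, so that $|\Phi^t\rho|\leq e^{L|t|}|\rho|$. The function $p(x,\xi)=\xi(V(x))$ is invariant under $\Phi^t$, and we set $\Sigma=\{p=0\}$. A covector $\rho\in\Sigma\setminus0$ is \textbf{trapped} if $\sup_{t\in\R}|\Phi^t\rho|<\infty$.

Let $\Gamma^s$ (resp. $\Gamma^u$) be the set of $\rho\in\Sigma$ whose forward (resp. backward) orbit is bounded. The fibers of these sets are vector spaces. If $x$ lies on the stable manifold of a hyperbolic fixed point, or of an orbit in a compact hyperbolic set, then
\begin{equation}\label{e:annih}
\Gamma^s_x=(T_xW^s(x))^\perp .
\end{equation}
Indeed, the linearized flow (on $TM$ in the first case, on $TM/\R V$ in the second) has an exponential dichotomy along the forward orbit of $x$, with stable space given by $T_xW^s(x)$. The same holds for $\Gamma^u$.

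\subsection{The nontrapping condition}
The next two statements are essentially known. They go back to Sacker and Sell~\cite{SS} and Ma\~n\'e~\cite{Ma}, and a related result for flows is in~\cite{PPT}. We include the proofs because the fixed points require some care.

\begin{lemm}\label{l:convex}
If there is no trapped covector, there are $C,c>0$ such that, for $\rho\in\Sigma$ and $a\leq t\leq b$,
\begin{equation}\label{e:convex}
|\Phi^t\rho|\leq Ce^{-c\min(t-a,b-t)}\max(|\Phi^a\rho|,|\Phi^b\rho|).
\end{equation}
\end{lemm}
\begin{proof}
By compactness, there is $T_0$ such that $\max_{|t|\leq T_0}|\Phi^t\rho|\geq2|\rho|$ on $\Sigma$. For $\rho\neq0$, the maximum of $|\Phi^s\rho|$ on $[a,b]$ is thus attained within $T_0$ of an endpoint, so it is at most $e^{LT_0}\max(|\Phi^a\rho|,|\Phi^b\rho|)$. By iteration, this maximum is at least $2^k|\Phi^t\rho|$ if $kT_0\leq\min(t-a,b-t)$.
\end{proof}

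\begin{prop}\label{p:AS}
The flow satisfies Axiom A and strong transversality if and only if there is no trapped covector.
\end{prop}
\begin{proof}
By~\eqref{e:annih}, strong transversality and the absence of trapped covectors are equivalent for Axiom A flows. It remains to prove Axiom A when there is no trapped covector.

By~\eqref{e:convex}, every $\rho\in\Gamma^s$ satisfies $\Phi^t\rho\to0$, and then $|\Phi^t\rho|\leq Ce^{-ct}|\rho|$ for $t\geq0$. Hence $\Gamma^s$ is closed, and so is $\Gamma^u$. The dimensions $d_s(x)$, $d_u(x)$ of their fibers are therefore upper semicontinuous. They are constant along orbits, and $d_s+d_u\leq n-1$ at regular points. At a fixed point $o$, the linearization has no imaginary eigenvalue, so $o$ is hyperbolic and $d_s(o)+d_u(o)=n$. Let $Z_j$ be the set of regular points where $d_s=j$ and $d_u=n-1-j$. It is invariant, and closed in the set of regular points.

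\emph{Step 1: if $x$ is regular, every regular point $y\in\omega(x)$ belongs to $Z_{d_s(x)}$.} We have $d_s(y)\geq d_s(x)$. Let $F$ be a complement of $\Gamma^s_x$ in $\Sigma_x$. Then $|\Phi^t\rho|\to\infty$ uniformly on the unit sphere of $F$, since otherwise~\eqref{e:convex} would produce a unit vector of $F\cap\Gamma_x^s$. Take $t_k\to\infty$ such that $\varphi^{t_k}x\to y$ and $\Phi^{t_k}F$ converges. By~\eqref{e:convex} on $[0,t_k]$, the limit is contained in $\Gamma^u_y$. So $d_u(y)\geq n-1-d_s(x)$, which proves the claim. Symmetrically, the regular points of $\alpha(x)$ belong to $Z_{n-1-d_u(x)}$.

\emph{Step 2: separation from the fixed points.} The set $Z_j$ cannot meet both $W^s(o)$ and $W^u(o)$, as~\eqref{e:annih} would give $d_s(o)+d_u(o)=n-1$. On the other hand, orbit segments that cross a small ball around $o$ and pass closer and closer to $o$ accumulate on both $W^s(o)\setminus\{o\}$ and $W^u(o)\setminus\{o\}$. With Step 1, this shows that a limit set either is a fixed point or contains none.

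Let $K_j$ be the set of points of $Z_j$ that converge to a fixed point in neither time direction. For the same reason, its closure contains no fixed point. This closure is then an invariant subset of $Z_j$, so $K_j$ is compact. Over $K_j$, the dual bundle $\Sigma$ of $TM/\R V$ has the hyperbolic splitting $\Gamma^s\oplus\Gamma^u$. Hence $K_j$ is a hyperbolic set.

\emph{Step 3: conclusion.} Give $K_j$ the index $j+\frac12$, and a fixed point $o$ the index $d_s(o)$. Each limit set lies in one of these disjoint compact sets. For regular $x$, Step 1 and~\eqref{e:annih} yield
$$\operatorname{ind}\omega(x)\leq d_s(x)+\tfrac12\leq n-d_u(x)-\tfrac12\leq\operatorname{ind}\alpha(x),$$
with equality throughout only if $x$ belongs to some $K_j$. The sets $K_j$ and the fixed points thus form a Morse decomposition, and their union contains the chain recurrent set~\cite{Co}. The chain recurrent set is therefore hyperbolic, which implies Axiom A~\cite{FrS}.
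\end{proof}

\section{Construction of the anisotropic spaces}\label{s:spaces}

We prove $(1)\Rightarrow(4)$ in Theorem~\ref{t:main}. We follow the scheme of~\cite{FS}, made uniform as in~\cite{GB}. The escape function comes from a quadratic form of the type used by Lewowicz~\cite{Le}.

\subsection{The escape function}
By Proposition~\ref{p:AS} and Lemma~\ref{l:convex}, there is $T$ such that $\max(|\Phi^T\rho|,|\Phi^{-T}\rho|)\geq2|\rho|$ on $\Sigma$. Set
$$Q(\rho)=\int_0^T\left(|\Phi^t\rho|^2-|\Phi^{-t}\rho|^2\right)dt-C_1p(\rho)^2,\qquad q=Q/|\xi|^2 .$$
Then $\widehat VQ=|\Phi^T\rho|^2+|\Phi^{-T}\rho|^2-2|\rho|^2$ is at least $|\xi|^2$ on $\Sigma_\eps:=\{|p|\leq\eps|\xi|\}$, for some $\eps>0$. We choose $C_1$ so that $q\leq-1$ outside $\Sigma_\eps$. There are then $\delta\in(0,1)$ and a $\Cu$ neighborhood $\mathcal U$ of $V$ such that every $V'\in\mathcal U$ satisfies
$$\widehat{V'}Q\geq\tfrac12|\xi|^2\ \text{on }\Sigma_\eps,\qquad\widehat{V'}q\geq\tfrac14\ \text{on }\{|q|\leq\delta\},\qquad\xi(V')\neq0\ \text{outside }\Sigma_{\eps/2}.$$
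Let $\psi$ be smooth and odd, with $\psi'>0$ on $(-\delta,\delta)$ and $\psi=1$ on $[\delta,\infty)$. Let $f>0$ be smooth and homogeneous of degree one on $T^*M\setminus0$, with $f=|Q|^{1/2}$ on $\{|q|\geq\delta/2\}$. Let $G$ be a smooth function equal to $\psi(q)\log f$ for $|\xi|\geq1$. There,
$$\widehat{V'}G=\psi'(q)(\widehat{V'}q)\log f+\psi(q)\,\widehat{V'}\log f.$$
For large $|\xi|$, the first term is nonnegative, and it tends to $+\infty$ on $\{|q|\leq\delta/2\}$. The second one is bounded, and it equals $\psi(q)\widehat{V'}Q/(2Q)$ on $\{|q|\geq\delta/2\}$. Hence, for large $|\xi|$ and uniformly in $V'\in\mathcal U$,
\begin{equation}\label{e:escape}
\widehat{V'}G\geq-C\ \text{ everywhere},\qquad\widehat{V'}G\geq c>0\ \text{ on }\Sigma_\eps .
\end{equation}

\subsection{The Fredholm estimate}
Given $N>0$, let $\mathbf A$ be an invertible elliptic operator with symbol $e^{-NG}$. Then $\mathbf A^{-1}L^2=\mathcal H^m$ with $m=-N\psi(q)$, and the symbolic calculus gives
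$$P:=\mathbf AV'\mathbf A^{-1}=V'+N\Op(\widehat{V'}G)\mod\Psi^{-1+0}.$$
By~\eqref{e:escape} and the sharp G\aa rding inequality, $\re\la Pu,u\ra\geq-C\|u\|^2$ for smooth $u$. By Gronwall's lemma and density, $\mathcal H^m$ is admissible for $V'$. The invariant subspace $\Ci(M)$ is a core for the generator.

Let $B\in\Psi^0$ be microsupported outside $\Sigma_{\eps/2}$, with symbol $1$ outside $\Sigma_\eps$. The same inequality gives
$$\re\la(P+z)u,u\ra\geq(\re z+cN-C_0)\|u\|^2-C\|Bu\|^2-C\|u\|^2_{H^{-1/4}},$$
where $C_0=\frac12\sup_{\mathcal U}\|\dv V'\|_\infty$. Since $P+z$ is elliptic on the microsupport of $B$, we obtain, for $\re z>C_0-cN$,
$$\|u\|\leq C_z\left(\|(P+z)u\|+\|u\|_{H^{-1/4}}\right).$$
Thus $P+z$ is semi-Fredholm on this half-plane. It is invertible for large $\re z$, so it has index $0$, and its inverse is meromorphic with polar parts of finite rank. As $N$ is arbitrary, (4) follows.

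\section{Renewal of wave packets}\label{s:renewal}

\subsection{Localized families}
We choose an orthonormal basis of each $T_xM$, which gives normal coordinates $y$ centered at $x$. All estimates are uniform in these choices. Consider a family of pairs $(\rho,f)$, where $\rho=(x,\xi)$ has large norm $\lambda=|\xi|$ and $f\in\Ci(M)$. We call it \textbf{localized} if, with uniform constants, $\|f\|_{L^2}\leq C$ and
$$f(y)=e^{i\xi\cdot y}b(y),\qquad\operatorname{supp}b\subset\{|y|\leq C\lambda^{-1/4}\},\qquad|\partial^\alpha b|\leq C_\alpha\lambda^{n+3|\alpha|/4}.$$
The Fourier transform $\hat f(\eta)$ is then $O(\lambda^{-\infty}\la\eta\ra^{-\infty})$ for $|\eta-\xi|\geq\lambda^{7/8}$. Consequently $\|f\|_{H^s}\leq C_s\lambda^s$ for all $s\in\R$. Moreover, a pseudodifferential operator maps $f$ to $O(\lambda^{-\infty})$ in $\Ci$ as long as $\rho$ stays outside a conic neighborhood of its microsupport. By Taylor's formula, the pairs $(\hat g\rho,f\circ g^{-1})$ also form a localized family for any fixed diffeomorphism $g$.

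The following Proposition is the only place where we use that $\cB$ is robust or of Sobolev type.

\begin{prop}[Renewal]\label{p:renewal}
Let $\cB$ be robust for $V$, or an anisotropic Sobolev space. There is $t_1\in[0,1]$ with the following property. For every localized family, there is $C$ such that, whenever $(\rho,f)$ and $(\Phi^{t_1}\rho,e)$ belong to the family,
$$\boxed{\|e\|_{\cB}\,|\la u,f\ra_{L^2}|\leq C|\rho|^n\|u\|_{\cB}\qquad\text{for all }u\in\Ci(M).}$$
\end{prop}

Once $t_1$ is fixed, it suffices by compactness to treat $\rho$ in a small conic neighborhood of a given $\rho_0\neq0$. For $\cB=\mathcal H^m$ we take $t_1=0$. Then $\|e\|_{\mathcal H^m}\leq C\lambda^{m(\rho_0)+1}$ and $\|f\|_{\mathcal H^{-m}}\leq C\lambda^{-m(\rho_0)+1}$, and we conclude by duality since $n\geq2$. In the rest of this section, $\cB$ is robust.

\subsection{A family of nearby flows}
Embed $M$ in a Euclidean space, and let $\cY$ be the finite dimensional space spanned by the vector fields $a\nabla b$, where $a$ and $b$ are restrictions of affine functions. The linear maps
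$$Y\in\cY\mapsto j^1_xY\qquad\text{and}\qquad Y\in\cY\mapsto(Y(x),Y(x'))$$
are onto for all $x\neq x'$. This remains true after a $\Cu$ small perturbation of a basis of $\cY$. Indeed, for $x'$ close to $x$ the second property follows from the first by taking a difference quotient, and elsewhere one uses compactness.

Let $g_Y$ be the time $t_0$ map of $V+Y$, and $h_Y=g_Y^{-1}$. The derivative of $h_Y$ in the direction $\dot Y$ is $-dh_Y\cdot\int_0^{t_0}(\varphi_{V+Y}^{-s})^*\dot Y\,ds$. After division by $t_0$, the integral tends to $\dot Y$ in $\Cu$ as $t_0\to0$. We can thus fix $t_0\leq1/2$ and an open ball $\cY_0\subset\cY$ around $0$ such that
\begin{equation}\label{e:subm}
Y\mapsto j^1_xh_Y\quad\text{and}\quad Y\mapsto(h_Y(x),h_Y(x'))\quad\text{are submersions on $\cY_0$ for all }x\neq x'.
\end{equation}
We also require that $\cB$ be admissible for $V+Y$ when $Y\in\cY_0$, and we set $t_1=2t_0$.

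The operators $S_Yu:=u\circ h_Y$ are bounded on $\cB$. For smooth $u$, the map $Y\mapsto S_Yu\in\cB$ is continuous, so $\|S_Y\|_{\cB\to\cB}$ is lower semicontinuous. By Baire's theorem, it is locally bounded on a dense open set $\cY_1\subset\cY_0$.

\subsection{Averaging over the family}
For $K\in\Ci(M\times M)$, set $\mathcal RK(Y)=\int_MK(x,h_Y(x))\,dx$. The transpose $\mathcal R^*c$ of this transform is the Schwartz kernel of $\int c(Y)S_Y\,dY$. The next Lemma is an instance of Guillemin's theorem on generalized Radon transforms~\cite[Ch.~VI]{GS}, and we prove it directly.

\begin{lemm}\label{l:radon}
Let $0\leq\chi\in\Ci_c(\cY_0)$. Then $\mathcal N=\mathcal R^*\chi\mathcal R$ is a classical pseudodifferential operator of order $-n$ on $M\times M$. It is elliptic at $(\hat g_Y\rho,-\rho)$ whenever $\rho\neq0$ and $\chi(Y)>0$.
\end{lemm}
\begin{proof}
We have
$$\mathcal NK(x,y)=\iint\chi(Y)\,\delta_{h_Y(x)}(y)\,K(x',h_Y(x'))\,dx'\,dY.$$
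By the second part of~\eqref{e:subm}, the region where $x'$ is away from $x$ contributes a smooth kernel. We may thus insert a nonnegative cutoff equal to $1$ near $x'=x$, and work in local coordinates.

Write $h_Y(x')-h_Y(x)=B(x'-x)$, where $B$ is the mean of $dh_Y$ on the segment $[x,x']$. By the first part of~\eqref{e:subm}, the map $Y\mapsto(h_Y(x),B)$ is a submersion for $x'$ close to $x$. Pushing forward $\chi\,dY$ by this map, and applying $\mathcal N$ to $e^{i(\xi\cdot x+\eta\cdot y)}$, we find the full symbol
$$s(x,y,\xi,\eta)=\iint\kappa(x,x',y,B)\,e^{i(x'-x)\cdot(\xi+B^T\eta)}\,dx'\,dB,$$
where $\kappa\geq0$ is smooth and compactly supported in $(x',B)$.

For $|\xi|\geq C|\eta|$, integration by parts in $x'$ shows that $s$ decays rapidly with all its derivatives. For $|\xi|\leq2C|\eta|$, push $\kappa\,dB$ forward by the linear surjection $B\mapsto\zeta=B^T\eta/|\eta|$, and call $\tilde\kappa$ the resulting smooth density. The phase becomes $|\eta|(x'-x)\cdot(\zeta+\xi/|\eta|)$. Stationary phase in $(x',\zeta)$ shows that $s$ is a classical symbol, with leading term $(2\pi/|\eta|)^n\tilde\kappa$ evaluated at $x'=x$, $\zeta=-\xi/|\eta|$. This is positive if $y=h_Y(x)$ and $\xi=-(d_xh_Y)^T\eta$ for some $Y$ with $\chi(Y)>0$.
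\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:renewal} for robust spaces]
By~\eqref{e:subm}, the points $\hat h_Y\Phi^{2t_0}\rho_0$ with $Y\in\cY_0$ fill a neighborhood of $\Phi^{t_0}\rho_0=\hat g_0\rho_0$. Since $\cY_1$ is dense, there are $Y'\in\cY_0$ and $Y''\in\cY_1$ such that
$$\hat h_{Y'}\Phi^{2t_0}\rho_0=\hat g_{Y''}\rho_0.$$
Choose $0\leq\chi\in\Ci_c(\cY_1)$ with $\chi(Y'')>0$. Write $e=S_{Y'}e'$, so that $e'$ is localized at $\rho'=\hat h_{Y'}\Phi^{2t_0}\rho$.

The kernel $K(x,y)=e'(x)\overline{f(y)}$ is microlocalized at $(\rho',-\rho)$. For $\rho$ in a small cone around $\rho_0$, this point stays in a closed cone where $\mathcal N$ is elliptic. With a microlocal parametrix $\mathcal Q\in\Psi^n$, we get
$$K=\mathcal R^*c+K',\qquad c=\chi\,\mathcal R\mathcal QK,\qquad K'=O(\lambda^{-\infty})\ \text{in }\Ci(M\times M).$$
As $\mathcal R^*\chi$ is a smooth function, we have $\|c\|_{L^1}\leq C\|\mathcal QK\|_{L^1}\leq C\|K\|_{H^n}\leq C\lambda^n$. Applying these kernels to $u$ gives
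$$\la u,f\ra\,e'=\int c(Y)S_Yu\,dY+K'u.$$
The operators $S_Y$ are uniformly bounded on $\operatorname{supp}\chi$, and $\|K'u\|_\cB\leq C\|u\|_\cB$ because $\Ci\subset\cB\subset\mathcal D'$ continuously. It remains to apply the bounded operator $S_{Y'}$.
\end{proof}

\section{Trapped covectors create essential spectrum}\label{s:proof}

Property (4) implies (2) and (3). By Proposition~\ref{p:AS}, Theorem~\ref{t:main} will follow once we derive a contradiction from the following assumptions, which are in force in this section: \emph{there is a trapped covector, and $\cB$ is a space as in (2) or (3).}

\subsection{Wave packets of bounded energy}
We have no information on $R(z)$ for large $|\operatorname{Im}z|$. We therefore need packets with enough mass at bounded values of the selfadjoint operator $H=-i(V+\frac12\dv V)$. The unitary group $U_t=e^{-itH}$ satisfies
\begin{equation}\label{e:unitary}
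\cL^tu=U_t(j_tu),\qquad j_t=\exp\Big(\frac12\int_0^t\dv V\circ\varphi^s\,ds\Big).
\end{equation}
For $a\in\Ci_c(\R^n)$ and $\rho=(x,\xi)$ with $\lambda=|\xi|$ large, we set
$$e_{\rho,a}(y)=\lambda^{n/4}a(\lambda^{1/2}y)\,e^{i\xi\cdot y},$$
and we denote by $\mu_{\rho,a}$ the spectral measure of this function with respect to $H$.

\begin{lemm}\label{l:energy}
There are $\sigma_0>0$ and an invariant cone $\Sigma'\subset\Sigma\setminus0$ containing a trapped covector, with the following property. For every integer $r$, there are $c>0$ and a finite dimensional space $E\subset\Ci_c(\R^n)$ such that, for every $\rho\in\Sigma'$ with $\lambda$ large enough,
\begin{equation}\label{e:mass}
\mu_{\rho,a}([-\sigma_0,\sigma_0])\geq c\lambda^{-1/2}\|a\|_{L^2}^2
\end{equation}
for all $a$ in some subspace $E_\rho\subset E$ of dimension $r+1$.
\end{lemm}
It will be essential that $\sigma_0$ does not depend on $r$.
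\begin{proof}
In normal coordinates at $x$, set $\y=\lambda^{1/2}y$, $\hat\xi=\xi/\lambda$, $v=V(0)$ and $\vartheta=DV(0)^T\hat\xi$.

\emph{First case: $(v,\vartheta)\neq0$ for all $\rho\in\Sigma\setminus0$.} We take $\Sigma'=\Sigma\setminus0$. By compactness, $|v|+|\vartheta|$ is bounded below. For small $t$, the function $k(t)=\la U_te_{\rho,a},e_{\rho,a}\ra$ equals
$$\int m(t,y)\,a\big(\lambda^{1/2}\varphi^{-t}(y)\big)\,\overline{a(\y)}\,e^{i\xi\cdot(\varphi^{-t}(y)-y)}\,d\y,$$
with $m$ smooth and $m(0,0)=1$. The integrand vanishes unless $|\varphi^{-t}(0)|\leq C\lambda^{-1/2}$. As a function of $\y$, the phase is the sum of a constant, of the linear form $\lambda^{1/2}\hat\xi\cdot(D\varphi^{-t}(0)-1)\y$, and of a function bounded in $\Ci$. Moreover
$$\varphi^{-t}(0)=-tv+O(t^2),\qquad(D\varphi^{-t}(0)-1)^T\hat\xi=-t\vartheta+O(t^2).$$
Integrating by parts, we find $t_2>0$, depending only on $V$, such that $|k(t)|\leq C_a\la\lambda^{1/2}t\ra^{-2}$ for $|t|\leq t_2$.

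Since $\xi\cdot v=0$, Taylor's formula gives, for bounded $s$ and uniformly in $\rho$ as $\lambda\to\infty$,
$$k(\lambda^{-1/2}s)=\int a(\y-sv)\overline{a(\y)}\,e^{-is\vartheta\cdot\y+is^2\vartheta\cdot v/2}\,d\y+o(1)=\la e^{-is\ell}a,a\ra+o(1),$$
where $\ell=\vartheta\cdot\y-iv\cdot\partial_\y$.

Choose $\beta\in\Ci_c(-t_2,t_2)$ such that $\beta(0)>0$ and $\hat\beta\leq\mathbf 1_{[-\sigma_0,\sigma_0]}$ for some $\sigma_0$. A small multiple of $(\sigma_0^2+\partial_t^2)(\phi*\phi)$ works, with $\phi\neq0$ real, even and of small support, and $\sigma_0$ large. By dominated convergence,
$$\lambda^{1/2}\mu_{\rho,a}([-\sigma_0,\sigma_0])\geq\lambda^{1/2}\int\beta k\,dt=\beta(0)I_\ell(a)+o(1),\qquad I_\ell(a):=\int_\R\la e^{-is\ell}a,a\ra\,ds.$$
The error is uniform for $a$ in the unit ball of a finite dimensional space.

The Hermitian form $I_\ell$ is continuous on the Schwartz space and depends continuously on $\ell\neq0$. A metaplectic operator conjugates $\ell$ to multiplication by $\y_1$, for which the form is $2\pi\|a|_{\y_1=0}\|^2$. Since $n\geq2$, the form $I_\ell$ is nonnegative and has infinite rank on $\Ci_c$. It is thus positive definite on some $(r+1)$-dimensional subspace, and so are the nearby forms. As $\ell$ ranges in a compact set, finitely many such subspaces suffice, and we let $E$ be their sum.

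\emph{Second case: $v=\vartheta=0$ for some $\rho\neq0$.} The ray through $\rho$ consists of fixed points of $\Phi^t$, and we take it as $\Sigma'$. On this ray, $He_{\rho,a}=e_{\rho,H_\infty a}+o(1)$ in $L^2$, where
$$H_\infty=\tfrac12\hat\xi\cdot D^2V(0)(\y,\y)-i(DV(0)\y)\cdot\partial_\y-\tfrac i2\dv V(x).$$
Since $\vartheta=0$, this operator commutes with multiplication by $e^{iR\hat\xi\cdot\y}$. Fix $a_0\in\Ci_c$ of norm one and set $\sigma_0=4(\|H_\infty a_0\|+1)$. Let $E=E_\rho$ be spanned by the functions $e^{ijR\hat\xi\cdot\y}a_0$ with $0\leq j\leq r$. For $R$ large, the Riemann-Lebesgue lemma shows that they are independent and that $\|H_\infty a\|\leq\sigma_0\|a\|/4$ on $E$. Hence $\|He_{\rho,a}\|\leq\sigma_0\|e_{\rho,a}\|/2$ for large $\lambda$, and Chebyshev's inequality gives~\eqref{e:mass}.
\end{proof}

\subsection{Using the discrete spectrum}
Fix $\omega\geq10A_0$ such that $\|\cL^t\|_{\cB\to\cB}\leq Ce^{\omega t/10}$. For an integer $m\geq1$, set $\tau=m/\omega$ and
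$$\gamma(t)=\frac{\omega^mt^{m-1}e^{-\omega t}}{(m-1)!},\qquad\mathbf M_{\tau,\sigma}=\int_{\tau/2}^{2\tau}\gamma(t)e^{i\sigma t}\cL^t\,dt.$$
The function $\gamma$ is a probability density on $\R_+$, with $\int\gamma e^{\omega t/2}dt=2^m$ and $\int\gamma e^{-\omega t}dt=2^{-m}$. Therefore
\begin{equation}\label{e:tail}
\int_{\R_+\setminus[\tau/2,2\tau]}\gamma(t)e^{\omega t/10}dt\leq2^me^{-4m/5}+2^{-m}e^{11m/20}\leq2e^{-m/10}.
\end{equation}

\begin{lemm}\label{l:contract}
There are $C>0$ and a subspace $\cB_0\subset\cB$ of finite codimension such that $\|\mathbf M_{\tau,\sigma}u\|_\cB\leq Ce^{-A_0\tau/2}\|u\|_\cB$ for all $u\in\cB_0$, $m\geq1$ and $|\sigma|\leq\sigma_0$.
\end{lemm}
\begin{proof}
The closed discs with center $\omega-i\sigma$, $|\sigma|\leq\sigma_0$, and radius $\omega+3A_0/4$ fill a compact subset of $\{\re z>-A_0\}$. Let $\cB_0$ be the common kernel of the coefficients of the polar parts of $R(z)$ in this set. For $u\in\cB_0$, the function $R(z)u$ is holomorphic there and bounded by $C\|u\|_\cB$. Cauchy's inequality for its derivative of order $m-1$ gives
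$$\|\omega^mR(\omega-i\sigma)^mu\|_\cB\leq C\Big(1+\frac{3A_0}{4\omega}\Big)^{-m}\|u\|_\cB\leq Ce^{-A_0\tau/2}\|u\|_\cB.$$
Since $\omega^mR(\omega-i\sigma)^m=\int_0^\infty\gamma(t)e^{i\sigma t}\cL^tdt$, we conclude by~\eqref{e:tail}.
\end{proof}

\subsection{Decay of the norms along the flow}
We apply Lemma~\ref{l:energy} with $r=\operatorname{codim}\cB_0$, and we define
$$\mathfrak w(\rho)=\max\{\|e_{\rho,a}\|_\cB:\ a\in E,\ \|a\|_{L^2}=1\}.$$

\begin{prop}\label{p:step}
There is $\lambda_0$ such that, for every $\rho\in\Sigma'$ with $\lambda=|\rho|\geq\lambda_0$, one can find $s\in\left[1,1+\frac{\log\lambda}{20L}\right]$ with $\mathfrak w(\Phi^s\rho)\leq e^{-s}\mathfrak w(\rho)$.
\end{prop}
\begin{proof}
Take $m=\lfloor\omega\log\lambda/(40L)\rfloor$, so that $e^{2L\tau}\leq\lambda^{1/20}$ and $\lambda\leq Ce^{40L\tau}$. As $\dim E_\rho>\operatorname{codim}\cB_0$, there is $a\in E_\rho$ of norm one such that $e:=e_{\rho,a}$ belongs to $\cB_0$. For $0\leq t\leq2\tau$, set $f_t=j_t(x)^{-1}\cL^te$, where $\rho=(x,\xi)$. We have $\lambda^{-n/40}\leq j_t(x)\leq\lambda^{n/40}$. On the support of $e$, we have $|\log j_t-\log j_t(x)|\leq Ce^{Lt}\lambda^{-1/2}$. Thus~\eqref{e:unitary} yields
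\begin{equation}\label{e:freeze}
\|f_t-U_te\|_{L^2}\leq C\lambda^{-9/20}.
\end{equation}

\emph{The pairs $(\Phi^t\rho,f_t)$ form a localized family.} Let $g$ be the expression of $\varphi^{-t}$ in the normal coordinates at $\varphi^t(x)$ and $x$. Gronwall's lemma and induction give $|\partial^\alpha g|\leq C_\alpha e^{L|\alpha|t}\leq C_\alpha\lambda^{|\alpha|/20}$. The amplitude of $f_t$ relative to $\Phi^t\rho$ is
$$b(y)=j_t(x)^{-1}\lambda^{n/4}a(\lambda^{1/2}g(y))\,e^{i\theta(y)},\qquad\theta(y)=\xi\cdot(g(y)-Dg(0)y).$$
It is supported in $\{|y|\leq C\lambda^{-9/20}\}$. On this set, $|\nabla\theta|\leq C\lambda^{13/20}$, and $|\partial^\alpha\theta|\leq C_\alpha\lambda^{1+|\alpha|/20}$ for $|\alpha|\geq2$. Hence $|\partial^\alpha b|\leq C_\alpha\lambda^{n/2+13|\alpha|/20}$. Since $\lambda^{19/20}\leq|\Phi^t\rho|\leq\lambda^{21/20}$, the claim follows.

\emph{A lower bound in $L^2$.} Set $F(\nu)=\int_{\tau/2}^{2\tau}\gamma(t)j_t(x)e^{-it\nu}dt$. Then $F(0)\geq\frac12\lambda^{-n/40}$, and $|F(\nu)|\geq F(0)/2$ for $|\nu|\leq1/(2\tau)$. By~\eqref{e:mass}, there is $\sigma\in[-\sigma_0,\sigma_0]$ such that $\mu_{\rho,a}$ gives mass at least $c\lambda^{-1/2}/\tau$ to the interval of center $\sigma$ and length $1/\tau$. Consider the smooth function
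$$u=\mathbf M_{\tau,\sigma}e=\int_{\tau/2}^{2\tau}\gamma(t)j_t(x)e^{i\sigma t}f_t\,dt.$$
By~\eqref{e:freeze}, for large $\lambda$,
$$\|u\|_{L^2}\geq\|F(H-\sigma)e\|_{L^2}-CF(0)\lambda^{-9/20}\geq cF(0)\lambda^{-1/4}\tau^{-1/2}.$$
On the other hand, $\|u\|_{L^2}^2\leq F(0)\max_t|\la u,f_t\ra|$. So there is $t\in[\tau/2,2\tau]$ such that
$$|\la u,f_t\ra|\geq cF(0)\lambda^{-1/2}\tau^{-1}\geq\lambda^{-n}.$$

\emph{Renewal.} Set $s=t+t_1$. We apply Proposition~\ref{p:renewal} to $f_t$ and to all the packets $e_{\Phi^s\rho,a'}$ with $a'\in E$ of norm one, and then Lemma~\ref{l:contract} to $u$:
$$\mathfrak w(\Phi^s\rho)\leq C\lambda^{n}|\Phi^t\rho|^n\|u\|_\cB\leq C\lambda^{3n}e^{-A_0\tau/2}\mathfrak w(\rho)\leq Ce^{-5nL\tau}\mathfrak w(\rho).$$
As $s\leq2\tau+1$, the factor $Ce^{-5nL\tau}$ is at most $e^{-s}$ for large $\lambda$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t:main}}
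Let $\rho\in\Sigma'$ be trapped, and set $\lambda(t)=|\Phi^t\rho|$. There are $C_2$ and arbitrarily long intervals $[a,b]$ such that
$$\max(\lambda(a),\lambda(b))\leq C_2\min_{[a,b]}\lambda.$$
Since $\lambda$ is bounded above, this is clear if it is bounded away from zero on a half-line. Otherwise, take the closure of the component of $0$ in $\{\lambda>\eps\}$, and let $\eps\to0$.

Given such an interval, dilate $\rho$ so that $\min_{[a,b]}\lambda=\lambda_0$. Starting from $\Phi^a\rho$, apply Proposition~\ref{p:step} repeatedly, and let $b'$ be the last time reached in $[a,b]$. Then
\begin{equation}\label{e:final}
\mathfrak w(\Phi^{b'}\rho)\leq e^{-(b'-a)}\mathfrak w(\Phi^a\rho),\qquad b-b'\leq1+\frac{\log\lambda(b')}{20L}.
\end{equation}
The second inequality gives $C_2\lambda_0\geq\lambda(b)\geq e^{-L}\lambda(b')^{19/20}$. Thus $\lambda(a)$, $\lambda(b')$ and $b-b'$ are bounded independently of the interval.

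Packets whose frequency lies in a fixed compact range are bounded in $\Ci(M)$, and their $L^2$ norm is bounded below. As $\Ci\subset\cB\subset\mathcal D'$ continuously, their norm in $\cB$ is bounded above and below. This contradicts~\eqref{e:final} when $b-a\to\infty$. \qed

\section{Meromorphic correlations and absorbing screens}\label{s:screens}

We now prove Theorem~\ref{t:corr}. The direct implication follows from property (4) of Theorem~\ref{t:main}. For the converse, it is convenient to reverse time, which does not affect Axiom A or transversality. So let $X$ be a vector field with flow $\phi^t$. For $W\in\Ci(M)$ and $\re z>\|W\|_\infty$, we set
$$F_W(z)=\int_0^\infty\!\!\int_M\psi_1(x)\psi_2(\phi^tx)\,e^{-zt-\int_0^tW(\phi^sx)ds}\,dx\,dt=\int_M\psi_1\,(z+W-X)^{-1}\psi_2\,dx.$$
We say that $X$ has \textbf{property (M)} if, for every real $b\in\Ci(M)$, the field $-X/(1+sb)$ has meromorphic correlations for all small real $s$. Under the assumption of the converse, every $X$ in a $\Cu$ neighborhood of $-V$ has this property.

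\subsection{From time changes to potentials}
Subharmonicity in a parameter is a known way to produce resonances~\cite{Ch}. Here we use it to propagate meromorphy, through the following form of Rothstein's theorem, see~\cite[Th.~1.4 and \S4]{JP}.

\begin{theo}\label{t:roth}
Let $\Omega\subset\C$ be an open disc and $I\subset\Omega$ a nontrivial compact real segment. Let $h>0$ be the harmonic measure of $I$ in $\Omega\setminus I$, extended by $1$ on $I$. Let $f$ be holomorphic on $\{|z-z_0|<r\}\times\Omega$. Suppose that $f(\cdot,w)$ extends meromorphically to $\{|z-z_0|<R\}$ for every $w\in I$, where $R>r$. Then $f$ extends meromorphically to $\{(z,w):|z-z_0|<r^{1-h(w)}R^{h(w)}\}$. In particular, if $R$ is arbitrary, it extends to $\C\times\Omega$.
\end{theo}

\begin{lemm}\label{l:potential}
Suppose that $X$ has property (M), and let $W$ be real. Then $F_W$ extends meromorphically to $\{|z|>3\|W\|_\infty\}$. If $\|W\|_\infty<1/3$, then $X/(1+W)$ has property (M).
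\end{lemm}
\begin{proof}
We may suppose that $W\neq0$. Let $\Omega=\{s:3|s|\|W\|_\infty<1\}$. The function $f(z,s)=F_{szW}(z)$ is holomorphic on the connected set $\{s\in\Omega,\ \re z>|sz|\|W\|_\infty\}$, which contains $\{|z-2|<1\}\times\Omega$. For real $s\in\Omega$,
$$(z+szW-X)^{-1}=\Big(z-\frac X{1+sW}\Big)^{-1}\frac1{1+sW}.$$
By (M) and Theorem~\ref{t:roth}, $f$ extends meromorphically to $\C\times\Omega$. It is holomorphic and equal to $F_W(z)$ at $(z,1/z)$ for large real $z$, so its restriction to the curve $s=1/z$ proves the first claim.

If $\|W\|_\infty<1/3$, the restriction to $s=1$ shows that $-X/(1+W)$ has meromorphic correlations. The small time changes of this field are of the same form, which proves the second claim.
\end{proof}

\subsection{From potentials to screens}
Let $D$ be a finite disjoint union of closed $(n-1)$-discs transverse to $X$. Let $g\in\Ci(D,\R)$ be equal to $1$ near $\partial D$, and let $\psi_1,\psi_2$ vanish near $D$. For large $\re z$, set
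$$F^g(z)=\int_0^\infty\!\!\int_Me^{-zt}\psi_1(x)\psi_2(\phi^tx)\prod_{0<s<t,\ \phi^sx\in D}g(\phi^sx)\,dx\,dt.$$
The function $g$ is allowed to vanish, and the orbits that hit its zero set are absorbed.

\begin{prop}[Screens]\label{p:screen}
Suppose that $X$ has property (M) and that $F^g(z)=k(z)f(e^{-zT})$, where $T>0$, $k\not\equiv0$ is entire and $f$ is holomorphic near $0$. Then $f$ extends meromorphically to $\C$.
\end{prop}
\begin{proof}
Set $g_w=1+w(g-1)$. An orbit of length $t$ crosses $D$ at most $C(1+t)$ times, so $F^{g_w}(z)$ is holomorphic on $\{\re z>c\}\times\{|w|<2\}$ for some $c>0$.

For small real $w$, define $W(\phi^ty)=-\beta(t)\log g_w(y)$ for $y\in D$ and small $t$, and $W=0$ elsewhere. Here $\beta$ is a bump function of integral one with small support. Then $F^{g_w}=F_W$, and by Lemma~\ref{l:potential} this function extends meromorphically to $\{|z|>c\}$.

We apply Theorem~\ref{t:roth} with $z_0=(1+2i)\Lambda$, $r=\Lambda-c$ and $R=2\Lambda$, where $\Lambda$ is large, and we restrict to $w=1$. We find that $F^g$ is meromorphic on $\{|z-z_0|<(1+2\eps)\Lambda\}$, with $\eps>0$ independent of $\Lambda$. Hence $f(e^{-zT})$ extends meromorphically to the half-strip $\{\re z>-\eps\Lambda,\ |\operatorname{Im}z-2\Lambda|<\eps\Lambda\}$. This extension is $2i\pi/T$-periodic by analytic continuation. So $f$ extends to the disc of radius $e^{\eps\Lambda T}$, and we let $\Lambda\to\infty$.
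\end{proof}

Let us explain how this isolates orbits. Let $\Pi$ be the first return map to $D$, and let $O$ be a compact $\Pi$-invariant subset of the interior of $D$. Let $g_0$ be a smooth real function supported in a small neighborhood $\mathcal O$ of $O$. We take $g=g_0$ outside a thin collar of $\partial D$ disjoint from $\mathcal O\cup\Pi(\mathcal O)$. An orbit that starts in $\mathcal O$ and is not absorbed then crosses $D$ only inside $\mathcal O$.

Given components $D'$ and $D''$ of $D$, use flow box coordinates $\phi^ty$ and choose
$$\psi_1\,dx=\beta_1(t)a_1(y)\,dt\,dy,\qquad\psi_2=\beta_2(t)a_2(y).$$
Here $\beta_1$ and $\beta_2$ are bump functions supported at small negative and small positive times. The cutoffs $a_1\in\Ci_c(\mathcal O\cap D')$ and $a_2\in\Ci_c(\mathcal O\cap D'')$ equal $1$ on the corresponding parts of $\operatorname{supp}g_0$. If $\tau_j$ is the time of the $j$-th return, we obtain
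\begin{equation}\label{e:screen}
F^g(z)=k(z)\sum_{j\geq0}\int_{D'\cap\Pi^{-j}D''}e^{-z\tau_j(y)}\prod_{i=0}^jg_0(\Pi^iy)\,dy,
\end{equation}
with $k(z)=\int\beta_1e^{zt}dt\int\beta_2e^{-zt}dt$.

Suppose now that the converse in Theorem~\ref{t:corr} fails. By Lemma~\ref{l:normal} of the appendix and Lemma~\ref{l:potential}, there is a field with property (M) in one of the two normal forms (a), (b) of that Lemma. We rule out each of them.

\subsection{A nonhyperbolic closed orbit}
In case (a), split $y=(y_s,y_u,y_c)$ along the stable, unstable and central spaces of $P$. We take $g_0=g_s(y_s)g_u(y_u)g_c(y_c)$, with factors valued in $[0,1]$. The functions $g_s$ and $g_u$ equal $1$ near $0$. The function $g_c$ is $P$-invariant and equals $1$ only at $0$, which is possible because $P$ preserves a Euclidean norm on the central space. Then~\eqref{e:screen} reads $F^g(z)=k(z)f(e^{-zT})$, with
$$f(\zeta)=\sum_jc_j\zeta^j,\qquad c_j\asymp J^{-j}\int g_c^{j+1}dy_c,\qquad J=|\det P|_{E^u}|.$$
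The last integral tends to $0$, but more slowly than any exponential. So the radius of convergence of $f$ is $J$, while $c_jJ^j\to0$ prevents $f$ from having a pole on the circle $|\zeta|=J$. This contradicts Proposition~\ref{p:screen}.

\subsection{A nontransverse connection}
In case (b), the obstruction is arithmetic, as for Hecke's series~\cite{He}. Let $0\leq\chi\leq1$ be supported in $\mathcal O$ and equal to $1$ near $O$. For $w\in[1/2,1]$, take $g_0=\chi$ on $D'=D_1$ and $g_0=w\chi$ on $D''=D_2$.

An orbit counted in~\eqref{e:screen} returns $j$ times to $D_1$, leaves it from a point $q_1+y$ with $y$ small, reaches $D_2$, and returns there $l$ times. Hence $F^g(z)=we^{-zT_0}k(z)f(e^{-zT},w)$, where
$$f(\zeta,w)=\sum_{j,l\geq0}c_{j,l}\left(\frac{\zeta^{p_1}}{|\det P_1|}\right)^j(w\zeta^{p_2})^l,$$
$$c_{j,l}=\int_{y\text{ small}}\prod_{i=0}^j\chi\big(P_1^{-i}(q_1+y)\big)\prod_{i=0}^l\chi\big(P_2^i(q_2+By)\big)\,dy.$$
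By Proposition~\ref{p:screen} and Theorem~\ref{t:roth}, \emph{$f$ extends meromorphically to $\C^2$.}

Let us estimate $c_{j,l}$. The integrand vanishes unless $y$, $P_1^{-j}y$ and $P_2^lBy$ are bounded by a fixed constant. It equals $1$ when these three vectors are small enough, because by hyperbolicity the intermediate iterates are then small as well. Thus $c_{j,l}$ is comparable to the volume of the ellipsoid
$$\{|y|^2+|P_1^{-j}y|^2+|P_2^lBy|^2\leq1\}.$$
Let $(\ell'_a)$ and $(\ell''_b)$ be bases of complex linear forms with $\ell'_a\circ P_1=\mu_a\ell'_a$ and $\ell''_b\circ P_2=\nu_b\ell''_b$. Call a pair $(I,J)$ of index sets \emph{free} if the forms $\ell'_a$, $a\in I$, and $\ell''_b\circ B$, $b\in J$, are linearly independent. We compute the last two norms in these bases, and the Cauchy-Binet formula gives
$$c_{j,l}\asymp\exp\Big(-\max_{(I,J)\text{ free}}(j\alpha_I+l\beta_J)\Big),\qquad\alpha_I=-\sum_{a\in I}\log|\mu_a|,\quad\beta_J=\sum_{b\in J}\log|\nu_b|.$$
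Let $\Delta=\operatorname{conv}\{(\alpha_I,\beta_J):(I,J)\text{ free}\}-\R_+^2$. For $\zeta,w>0$, the series converges when the point
\begin{equation}\label{e:log}
\big(p_1\log\zeta-\log|\det P_1|,\ p_2\log\zeta+\log w\big)
\end{equation}
lies in the interior of $\Delta$, and diverges when it lies outside $\Delta$. The coefficients are nonnegative, so by Pringsheim's theorem in the variable $\zeta$, the function $f$ is singular when~\eqref{e:log} lies on $\partial\Delta$.

The number $\alpha_I$ is maximal only for $I_s=\{a:|\mu_a|<1\}$, and $\beta_J$ only for $J_u=\{b:|\nu_b|>1\}$. The corresponding forms span the annihilators of $E^u(P_1)$ and of $B^{-1}E^s(P_2)$. These annihilators intersect nontrivially, since the connection is not transverse. So $(I_s,J_u)$ is not free, whereas $(I_s,\emptyset)$ and $(\emptyset,J_u)$ are. Hence no point of $\Delta$ maximizes both coordinates, and $\partial\Delta$ contains an edge that is neither horizontal nor vertical. By the last condition in (b), its slope is irrational, and this remains true in the coordinates $(\log\zeta,\log w)$.

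The polar set of $f$ therefore contains an arc $t\mapsto(\zeta_0e^{t},w_0e^{\theta t})$, with $t$ in a real interval and $\theta$ irrational. Being a closed analytic set, it contains these points for all $t\in\C$, and also their closure. This closure is a real hypersurface of $\C^2$, which is impossible. Theorem~\ref{t:corr} is proved. \qed

\appendix
\section{Normal forms near a nonhyperbolic orbit or a tangency}

The next Lemma combines standard perturbation arguments with the theorem of Gan and Wen~\cite{GW}: \emph{if a vector field does not vanish, and if all closed orbits of all $\Cu$ fields in some $\Cu$ neighborhood of it are hyperbolic, then it satisfies Axiom A and has no cycle.}

\begin{lemm}\label{l:normal}
Let $X$ be a nonvanishing field that does not satisfy Axiom A with strong transversality. There are a smooth field $X_1$, arbitrarily $\Cu$ close to $X$, and a smooth real function $b$ with $\|b\|_\infty<1/3$, such that $X_1/(1+b)$ has a transverse section $D$ of one of the following types. Each disc carries coordinates in $\R^{n-1}$, and $O$ lies in the interior of $D$.
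\begin{enumerate}
\item[(a)] $D$ is one disc. Near $O=\{0\}$, the return time is a constant $T$, and the return map is a matrix $P$ which is diagonalizable over $\C$ and has an eigenvalue of modulus one.
\item[(b)] $D=D_1\sqcup D_2$ and $O=O_1\sqcup O_2$, where
$$O_1=\{0\}\cup\{P_1^{-j}q_1:j\geq0\},\qquad O_2=\{0\}\cup\{P_2^jq_2:j\geq0\}.$$
The matrices $P_1,P_2$ are hyperbolic and diagonalizable over $\C$, with $q_1\in E^u(P_1)\setminus0$ and $q_2\in E^s(P_2)\setminus0$. Moreover:
\begin{itemize}
\item near $O_1\setminus\{q_1\}$, $q_1$ and $O_2$, the return map is respectively $P_1$, an affine map $q_1+y\mapsto q_2+By$, and $P_2$;
\item the corresponding return times are constants $p_1T$, $T_0$ and $p_2T$, with $p_1,p_2$ positive integers;
\item $BE^u(P_1)+E^s(P_2)\neq\R^{n-1}$;
\item the two $\mathbb Q$-vector spaces spanned by the logarithms of the moduli of the eigenvalues of $P_1$ and of $P_2$ meet only at $0$.
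\end{itemize}
\end{enumerate}
\end{lemm}
\begin{proof}
We use three local operations on a smooth field, each performed in a flow box along a given orbit.
\begin{itemize}
\item By Franks' lemma~\cite[Appendix]{BGV}, a small change in the derivative of a transition map is realized by a $\Cu$ small perturbation.
\item Replacing a transition map by its affine part on a sufficiently small ball is a $\Cu$ small perturbation.
\item On a sufficiently small ball, a transit time can be replaced by any constant close to its value at the center, through a time change that is small in the supremum norm.
\end{itemize}

Suppose first that there are $\Cu$ fields $X_0$, arbitrarily close to $X$, with a nonhyperbolic closed orbit. This orbit is a parametrized curve of class $\mathcal C^2$. Approximate it in $\mathcal C^2$ by a smooth curve $\gamma$, and approximate $X_0$ in $\Cu$ by a smooth field. This field differs from $\dot\gamma$ by a $\Cu$ small error along $\gamma$, so a small correction makes $\gamma$ a closed orbit. Its linearized return map is close to the original one, and the three operations give (a).

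Otherwise, $X$ satisfies Axiom A and has no cycle by~\cite{GW}. Transversality then fails at a wandering point $x$, whose orbit joins two distinct basic sets. Fix a small flow box at $x$ that no orbit crosses twice. Closed orbits are dense in the basic sets, and local invariant manifolds vary continuously. So there are distinct closed orbits $\gamma_1,\gamma_2$ such that $W^u(\gamma_1)$ and $W^s(\gamma_2)$ contain discs arbitrarily $\Cu$ close to neighborhoods of $x$ in $W^u(x)$ and $W^s(x)$.

Near $\gamma_1$ and $\gamma_2$, we make the return maps linear and diagonalizable, and the return times constant and commensurable. We also obtain the last condition of (b), by raising the moduli of the eigenvalues of $P_2$ to a power close to $1$ and outside a countable set. These changes move the two discs as little as we wish. A small perturbation in the flow box then makes them intersect nontransversally.

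Take for $D_1,D_2$ small balls for adapted norms in the linearizing charts, whose boundaries avoid the connecting orbit. Let $q_1$ be the last point of this orbit in $D_1$, and $q_2$ its first point in $D_2$. The last two operations, performed in the flow box at $x$, make the transition from $q_1$ to $q_2$ affine with constant transit time. This gives (b).
\end{proof}

\end{document}
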